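\documentclass[10pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cR}{\mathcal R}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Wr}{\operatorname{Wr}}
\newcommand{\Span}{\operatorname{span}}
\title[Solitons on a periodic background]{Instability of solitons on a periodic background for non-integrable gKdV equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a stable soliton of a generalized Korteweg--de Vries equation moving through a periodic wave of small amplitude $\ve$. While the solution stays close to a soliton, the speed obeys a law $c'\approx\ve^4\Gamma$, with $\Gamma\ge0$. Among real analytic nonlinearities, $\Gamma$ vanishes identically only for the KdV, mKdV and Gardner equations. For every other one, every such soliton, and all wave numbers outside a discrete set, the soliton is unstable in the uniform norm and no traveling breather exists near it. For the quartic equation, we show that an arbitrarily small wave can amplify a soliton by any prescribed factor.
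\end{abstract}
\maketitle

\section{Introduction and Main Results}

This paper deals with real solutions of the generalized Korteweg--de Vries equation (gKdV)
\begin{equation}\label{gkdv}
u_t+(u_{xx}+f(u))_x=0,\qquad (t,x)\in\R\times\R,
\end{equation}
which do not decay at infinity. The equation is integrable when $f(u)=\alpha u^2+\beta u^3$ (the KdV, mKdV and Gardner equations).

A KdV soliton can travel forever through a periodic wave. The wave is only shifted, and the whole solution is periodic in time in a moving frame. These solutions were found by Kuznetsov and Mikhailov \cite{KM} and are now called \emph{traveling breathers}, see \cite{HMP}. Similar objects have been observed in experiments \cite{MCXH} and computed numerically for some non-integrable models \cite{CMH}. On the other hand, the theory of \emph{soliton turbulence} \cite{KY,ZPSY} predicts, on statistical and numerical grounds, that without integrability the largest solitons grow at the expense of weaker waves.

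Two questions follow. Which equations \eqref{gkdv} have traveling breathers? If there is none, what happens to the soliton? We answer them near a stable soliton on a small background.

\subsection{Setting and hypotheses}
Throughout, $f$ is real analytic on $\R$, $f(0)=f'(0)=0$, and $F(s)=\int_0^sf$. Suppose that $c>0$ and that, for some $s_c>0$,
\begin{equation}\label{H1}
2F(s_c)=cs_c^2,\qquad sf(s)-2F(s)>0\quad\text{on }(0,s_c].
\end{equation}
Then $Q_c''+f(Q_c)=cQ_c$ has an even, positive, exponentially decaying solution with $Q_c(0)=s_c$, and $Q_c(x-ct)$ is a soliton. We call $c$ \emph{admissible} if moreover the stability condition of \cite{We} holds:
\begin{equation}\label{H2}
M'(c)>0,\qquad M(c):=\int Q_c^2 .
\end{equation}
Admissible speeds form an open set. For $f(u)=u^2,u^3,u^4$, every $c>0$ is admissible.

For $k>0$, bifurcation from a simple eigenvalue gives the periodic traveling waves
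$$
\phi_\ve(t,x)=\Phi_\ve(kx+\Omega t+\theta_0),\qquad \Phi_\ve(\theta)=\ve\cos\theta+O(\ve^2),\qquad \Omega=k^3+O(\ve^2).
$$
Here $\Phi_\ve$ is even and $2\pi$-periodic, with mean zero and first harmonic $\ve\cos\theta$. Both $\Phi_\ve$ and $\Omega$ are analytic in $\ve$, $\Omega$ is even in $\ve$, and $\Phi_{-\ve}=\Phi_\ve(\cdot+\pi)$. The phase $\theta_0$ is arbitrary and plays no role, so we take $\theta_0=0$ in the proofs.

We write $\|\cdot\|$ for the $L^2$ norm, and $L^2_a$ for the space with norm $\|w\|_a=\|e^{ax}w\|$. The condition $u-\phi_\ve\in L^2_a$, $a>0$, says that the wave ahead of the soliton is $\phi_\ve$. It prescribes no asymptotic state behind. A traveling breather is a solution with $u(t+T_0,x+x_0)=u(t,x)$ for some $T_0>0$ and $x_0\in\R$.

\subsection{Previous results in non-integrable cases}
Under perturbations which decay at infinity, admissible solitons are orbitally stable \cite{We}. Asymptotic stability is due to Pego and Weinstein \cite{PW} and to Martel and Merle \cite{MM08}. In that setting the speed remains close to its initial value and converges.

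The closest results on the loss of integrability concern the collision of two solitons. Martel and Merle \cite{MM11} proved that it is inelastic for $f(u)=u^4$ when one soliton is much smaller than the other. Other speeds are treated in \cite{MM15,Q26}. Mu\~noz \cite{Mu} proved inelasticity for every $f$ with quadratic or cubic leading term such that $f^{(p)}(0)\ne0$ for some $p\ge4$, when the speeds satisfy $c_2\ll c_1\ll1$. A single collision of this kind changes the large soliton only slightly. To our knowledge, there was no rigorous result on traveling breathers, or on the growth of a soliton in a periodic wave, for a non-integrable equation \eqref{gkdv}.

\subsection{Main results}

\begin{thm}[Instability and non-existence of traveling breathers]\label{T1}
Suppose that $f$ is not a polynomial of degree at most $3$. Let $c_0$ be admissible and $0<a<\sqrt{c_0}$. There is a set $Z\subset(0,\infty)$, with finitely many points in each bounded interval, such that for every $k\in(0,\infty)\setminus Z$ there exist $\delta,\ve_0,C>0$ with the following property. Let $0<\ve<\ve_0$, and let $u$ solve \eqref{gkdv} on $[0,T]$ with
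\begin{gather}
u-\phi_\ve\in C([0,T];L^2_a),\qquad \|u(0)-\phi_\ve(0)-Q_{c_0}\|_a\le\delta,\label{data}\\
\inf_{\rho\in\R}\|u(t)-Q_{c_0}(\cdot-\rho)\|_{L^\infty}\le\delta\quad\text{for all }t\in[0,T].\label{tube0}
\end{gather}
Then $T\le C\ve^{-4}$. In particular:
\begin{enumerate}
\item the solution with $u(0)=Q_{c_0}+\phi_\ve(0)$ leaves the neighborhood \eqref{tube0} within a time $O(\ve^{-4})$;
\item no traveling breather satisfies \eqref{data}--\eqref{tube0} over one period.
\end{enumerate}
\end{thm}

This is a consequence of two more precise statements, for which we need a scattering coefficient. Let
$$
\cL=-\partial_y^2+c-f'(Q_c),\qquad A_c=\partial_y\cL,\qquad \omega=k^3+ck,
$$
and let $k_n$ be the real root of $k_n^3+ck_n=n\omega$. Thus $k=k_1<k_2<2k$. Put $\beta_0=f''(0)/(12k^2)$. We will see that
\begin{equation}\label{psichi}
(i\omega-A_c)\psi=0,\qquad (2i\omega-A_c)\chi=-\tfrac14\big(f''(Q_c)\psi^2\big)'
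\end{equation}
have unique bounded solutions with $\psi-e^{iky}\to0$ and $\chi-\beta_0e^{2iky}\to0$ at $+\infty$. As $y\to-\infty$,
\begin{equation}\label{defB}
\psi=e^{i(ky+\vartheta)}+o(1),\qquad \chi=\beta_0e^{2i(ky+\vartheta)}+Be^{ik_2y}+o(1),
\end{equation}
with $\vartheta\in\R$. The number $B=B(c,k)$ is the amplitude of a free second harmonic left behind the soliton. Define
\begin{equation}\label{Gamma}
\Gamma(c,k):=\frac{(k_2^2-k^2)(c+3k_2^2)}{2(c+k^2)M'(c)}\,|B(c,k)|^2\ \ge0 .
\end{equation}

\begin{thm}[Law for the speed]\label{T2}
Let $J$ be a compact interval of admissible speeds, $J_0$ a compact subset of its interior, $k>0$ and $0<a<\min_J\sqrt c$. There exist $\delta,\ve_0,\gamma,C>0$ such that the following holds for $0<\ve<\ve_0$ and $c_0\in J_0$. If a solution $u$ satisfies \eqref{data} and
\begin{equation}\label{tube}
\inf_{c\in J_0,\ \rho\in\R}\|u(t)-Q_c(\cdot-\rho)\|_{L^\infty}\le\delta\quad\text{for all }t\in[0,T],
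\end{equation}
then there are $C^1$ functions $c(t)\in J$ and $\rho(t)$ such that, on $[0,T]$,
$$
\|(u-\phi_\ve)(t,\cdot+\rho(t))-Q_{c(t)}\|_a\le C(\ve+\delta e^{-\gamma t}),\qquad
|c'(t)-\ve^4\Gamma(c(t),k)|\le C(\ve^6+\delta e^{-\gamma t}).
$$
\end{thm}

\begin{thm}[Classification]\label{T3}
Let $c$ be admissible. If $f$ is a polynomial of degree at most $3$, then $B(c,\cdot)\equiv0$. Otherwise $B(c,\cdot)$ has finitely many zeros in each bounded interval, and $|B(c,k)|\sim b\,k^m$ as $k\to0$, for some $b>0$ and some integer $m$.
\end{thm}

Theorem \ref{T1} does not say how the solution leaves \eqref{tube0}. Either the soliton grows, or the waves behind it cease to be small first. For the quartic equation we control those waves as well.

\begin{thm}[Amplification, quartic case]\label{T4}
Let $f(u)=u^4$ and $K>1$. For all small $k>0$, the solution of
$$
\mathbf c'(\tau)=\Gamma(\mathbf c(\tau),k),\qquad \mathbf c(0)=1,
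$$
increases to $K$ in a finite time $\tau_K$. For each such $k$ and all small $\ve$, there are a smooth solution $u$ of \eqref{gkdv} and a function $\rho$ such that
$$
\sup_{0\le t\le\tau_K\ve^{-4}}\|u(t)-Q_{\mathbf c(\ve^4t)}(\cdot-\rho(t))\|_{L^\infty}\le C\ve,
$$
with $C$ independent of $\ve$. The datum $u(0)$ vanishes near $-\infty$, and $u(0)-\phi_\ve(0)$ decays exponentially at $+\infty$.
\end{thm}

\begin{rem}
Theorems \ref{T1}--\ref{T3} require no smallness of the soliton, no closeness to an integrable equation, and no spectral or genericity assumption on $f$. A single admissible soliton detects whether the equation is one of the integrable ones.
\end{rem}

\begin{rem}
We do not treat backgrounds of large amplitude, nor decide whether $Z$ is empty. The data in Theorem \ref{T4} are prepared behind the soliton, and we do not know whether, for fixed $\ve$, the growth continues for all time.
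\end{rem}

\subsection{Sketch of the proof}
\begin{enumerate}
\item As in \cite{MM11,Mu}, we expand the solution in powers of the small wave and solve a hierarchy of linear problems around the soliton. A defect, here $B$, appears at second order.
\item A local conservation law gives the drift of the speed in terms of $|B|^2$, without computing the third and fourth order terms. This is analogous to the nonlinear Fermi golden rule \cite{SW}, and to the formal computation of radiation pressure on kinks in \cite{FLR}.
\item The expansion is justified in the weighted spaces of \cite{PW}. Behind the soliton, only smallness in $L^\infty$ is used.
\item To prove $B\not\equiv0$, we continue it to complex $k$. At one complex value, the tail of the soliton resonates with the wave, and the first Taylor coefficient of $f$ of order $p\ge4$ produces a pole. Interactions of tails were used to prove inelasticity in \cite{MM15}.
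\end{enumerate}
Section 2 constructs the approximate solution, Section 3 contains the stability results, and Section 4 proves Theorems \ref{T1}, \ref{T2} and \ref{T4}. Appendix A constructs the waves behind the soliton in the quartic case. Appendix B proves Theorem \ref{T3}.

\section{Construction of an approximate solution}

Fix $J$, $k$, $a$ as in Theorem \ref{T2}, and $a<a_0<\min_J\sqrt c$. We often write $Q$ for $Q_c$. Let $\cW$ be the space of smooth functions all of whose derivatives belong to $L^2_b$ for every $0<b\le a_0$. Its elements decay exponentially at $+\infty$ and grow subexponentially at $-\infty$. It is an algebra. The words \emph{exponentially small} and \emph{subexponential} always refer to all derivatives in $y$ and $c$, uniformly for $c\in J$.

\subsection{The linearized operator}
At $\pm\infty$, the solutions of $(\lambda-A_c)w=0$ behave like those of the constant coefficient equation, whose exponents are the roots of
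$$
p_\lambda(\mu)=\lambda+\mu^3-c\mu .
$$
For $0<b<\sqrt c$ and $\mu=-b+i\xi$ we have
\begin{equation}\label{symbol}
\re(c\mu-\mu^3)=-3b\xi^2-b(c-b^2)<0 .
\end{equation}
Counting the roots for large $\lambda>0$, we deduce the following when $\re\lambda\ge0$. One root has real part at most $-\sqrt c$. The other two have nonnegative real part, which is positive if $\re\lambda>0$. For $\lambda=i(\kappa^3+c\kappa)$, $\kappa\in\R$, the roots are $i\kappa$ and $-i\kappa/2\pm(c+3\kappa^2/4)^{1/2}$. Variation of constants then gives:
\begin{equation}\label{left}
\parbox{0.85\textwidth}{if, at $-\infty$, $w$ is subexponential and $(in\omega+\partial_y^3-c\partial_y)w$ is exponentially small, then $w-be^{ik_ny}$ is exponentially small there for some constant $b$.}
\end{equation}

Let $Y_c=\int_{-\infty}^y\partial_cQ_c$ and $E_c=\{w\in L^2_a:\int wQ_c=\int wY_c=0\}$. The next lemma combines the method of \cite{PW} with the virial identity of \cite{Ma,MM08}.

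\begin{lem}\label{lin}
Let $c\in J$.
\begin{enumerate}
\item[(i)] If $A_cw=\lambda w$ and $w\neq0$ decays exponentially at $\pm\infty$, then $\lambda=0$ and $w\in\mathbb CQ'$.
\item[(ii)] The only point of the spectrum of $A_c$ in $L^2_a$ with $\re\lambda\ge0$ is $0$. Its generalized eigenspace is $\Span(Q',\partial_cQ)$, with invariant complement $E_c$. Uniformly in $c\in J$, for some $C_0,\gamma_0>0$,
$$
\|e^{tA_c}w\|_a\le C_0e^{-\gamma_0t}\|w\|_a\quad(w\in E_c),\qquad
\|e^{tA_c}\partial_y^jg\|_a\le C(t_1)t^{-j/2}\|g\|_a\quad(j=0,1,\ t\le t_1).
$$
\item[(iii)] Let $S\in\cW$. For $n\ne0$, $(in\omega-A_c)W=S$ has a unique solution $W\in\cW$. Moreover
$$
-A_cW+G\,\partial_cQ-R\,Q'=S
$$
has a unique solution with scalars $G,R$ and $W\in\cW\cap E_c$. These solutions are smooth in $c$ if $S$ is.
\end{enumerate}
\end{lem}

\begin{proof}
(i) If $\re\lambda\ne0$, pairing the equation with $\cL w$ and with $Q$ gives $(\cL w,w)=0$ and $(w,Q)=0$. Under \eqref{H2}, the form of $\cL$ is nonnegative on $Q^\perp$ and vanishes there only on $\mathbb CQ'$ \cite{We}. So $w\in\mathbb CQ'$, which contradicts $\lambda\ne0$.

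Let $\re\lambda=0$ and $v=\cL w$, so that $\lambda v=\cL v'$. The function $m=-Q'/Q$ satisfies
$$
m'=\frac{Qf(Q)-2F(Q)}{Q^2}>0,\qquad m''-(c-f'(Q))m=3mm'-m^3 .
$$
Integrating by parts,
$$
0=\re\int(\cL v')\,\bar v\,m=-\frac32\int m'\,|v'+mv|^2 .
$$
Hence $v\in\mathbb CQ$ and $\lambda v=\cL v'=0$. If $\lambda\ne0$, then $v=0$ and $\lambda w=v'=0$, which is impossible. So $\lambda=0$. Then $v'=0$, $v=0$ and $w\in\ker\cL=\mathbb CQ'$.

(ii) By \eqref{symbol}, the semigroup of $-\partial_y^3+c\partial_y$ decays exponentially in $L^2_a$ and gains one derivative at the cost $t^{-1/2}$. Duhamel's formula gives the second estimate and the norm continuity of $e^{tA_c}$ in $c$. Since $f'(Q)$ decays, it also shows that the two semigroups differ by a compact operator. Therefore the spectrum in $\re\lambda\ge0$ consists of finitely many eigenvalues of finite multiplicity, and the semigroup decays exponentially on the complementary spectral subspace \cite[Section V.3]{EN}.

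Let $w$ be an eigenfunction with $\re\lambda\ge0$. It decays exponentially at $+\infty$, and also at $-\infty$ if $\re\lambda>0$. If $\lambda=i(\kappa^3+c\kappa)$, it is asymptotic to $be^{i\kappa y}$ at $-\infty$. For imaginary $\lambda$, the quantity
\begin{equation}\label{flux}
\re\big(\bar w'(\cL w)'\big)+\tfrac12|\cL w|^2
\end{equation}
is independent of $y$. Its limit on a wave $be^{i\kappa y}$ is $\frac12(c+\kappa^2)(c+3\kappa^2)|b|^2$. So $b=0$, and (i) applies.

Next, $A_c\partial_cQ=-Q'$. The equation $A_cw=\partial_cQ+bQ'$ has no solution, as one sees by pairing with $Q$ and using \eqref{H2}. Finally $A_c^*Q=0$ and $A_c^*Y_c=Q$, which identifies the complement. Uniformity follows from the compactness of $J$.

(iii) By (ii) there is a unique solution $W_b$ in each $L^2_b$, and $G,R$ do not depend on $b$. For $b<b'$, the function $W_b-W_{b'}$ solves the homogeneous equation, and lies in $L^2_b$ near $+\infty$ and in $L^2_{b'}$ near $-\infty$. By the location of the roots it lies in $L^2_b\cap L^2_{b'}$, so $W_b=W_{b'}$. Regularity in $y$ follows from the equation, and regularity in $c$ from the resolvent identity.
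\end{proof}

\subsection{Resolution of the linear systems}
Let $s=-\Omega/k$ be the speed of the periodic wave. We look for $u=U(\theta,y,c)$, where
$$
y=x-\rho(t),\qquad\theta=k\rho(t)+\Omega t,\qquad \rho'=c+R(c),\qquad c'=G(c).
$$
With $\sigma=c+R-s$, equation \eqref{gkdv} becomes
\begin{equation}\label{prof}
S[U]:=k\sigma\,U_\theta+G\,U_c-(c+R)U_y+(U_{yy}+f(U))_y=0 .
\end{equation}
For any $R$, $G$ and any constant $\vartheta$, the function $\Phi_\ve(\theta+ky+\vartheta)$ is a solution.

\begin{lem}\label{formal}
Equation \eqref{prof} has a real formal solution
$$
U=Q_c(y)+\Phi_\ve(\theta+ky)+\sum_{j\ge1}\ve^jW_j=:\sum_{j\ge0}\ve^jU_j,\qquad (R,G)=\sum_{j\ge2,\ j\ \mathrm{even}}\ve^j(R_j,G_j),
$$
smooth in $c\in J$. Each $W_j$ is a combination of the $e^{in\theta}$ with $|n|\le j$ and $n\equiv j\pmod 2$, with coefficients in $\cW$.
\end{lem}

\begin{proof}
At order $\ve^j$ the equation reads
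$$
(\omega\partial_\theta-A_c)W_j+G_j\partial_cQ-R_jQ'=S_j,
$$
where $S_j$ is determined by the lower orders and contains only the stated harmonics. The terms involving $\Phi_\ve$ alone cancel. Every other term contains a derivative of $Q$, some $W_i$ or one of its derivatives, or a factor $f^{(l)}(Q)-f^{(l)}(0)$. So $S_j$ has coefficients in $\cW$, and Lemma \ref{lin}(iii) applies to each harmonic. For odd $j$ there is no harmonic $n=0$, and $R_j=G_j=0$.
\end{proof}

Write $\langle\cdot\rangle$ for the average in $\theta$. Then $U_1=\re(e^{i\theta}\psi)$ and $U_2=\langle U_2\rangle+\re(e^{2i\theta}\chi)$, where $\psi,\chi$ solve \eqref{psichi}. By \eqref{left} and the conservation of \eqref{flux}, $\psi$ has the form \eqref{defB}. Applying \eqref{left} to $\chi-\beta_0e^{2i(ky+\vartheta)}$ gives the rest of \eqref{defB}. The errors are exponentially small, and $B$ is smooth in $c$.

\subsection{Computation of the drift}

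\begin{prop}\label{drift}
We have $G_2=0$, $\langle U_2\rangle\to0$ as $y\to-\infty$, and $G_4=\Gamma(c,k)$.
\end{prop}

\begin{proof}
All identities below are between formal series in $\ve$. Let $\phi=\Phi_\ve(\theta+ky+\vartheta')$, with $\vartheta'$ arbitrary. It satisfies $\phi_{yy}+f(\phi)-s\phi+b=0$ for a constant $b=O(\ve^2)$. Set
$$
H=U_{yy}+f(U)-sU+b,\qquad e(U)=\tfrac12U_y^2-F(U)+\tfrac s2U^2-bU .
$$
Equation \eqref{prof} says that $(k\sigma\partial_\theta+G\partial_c-\sigma\partial_y)U=-H_y$. Hence
\begin{equation}\label{cons}
G\,\partial_c\langle e(U)\rangle+\partial_y\mathcal J=0,\qquad
\mathcal J:=\big\langle U_yH_y-\tfrac12H^2-\sigma e(U)+\sigma e(\phi)\big\rangle .
\end{equation}
Here $\langle e(\phi)\rangle$ depends neither on $y$ nor on $\vartheta'$.

Put $w=U-\phi$. Then $H=w_{yy}+f(\phi+w)-f(\phi)-sw$, and $e(U)-e(\phi)=(\phi_yw)_y+e_2$, with
$$
e_2=\tfrac12w_y^2+\tfrac s2w^2-\big(F(\phi+w)-F(\phi)-f(\phi)w\big).
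$$
Since $H_y=\sigma w_y-k\sigma w_\theta-GU_c$ and $k\phi_\theta=\phi_y$, an integration by parts in $\theta$ gives
$$
\langle\phi_yH_y\rangle=\sigma\langle(\phi_yw)_y\rangle-G\langle\phi_yU_c\rangle .
$$
The terms linear in $w$ therefore cancel:
\begin{equation}\label{Jquad}
\mathcal J=\big\langle w_yH_y-\tfrac12H^2-\sigma e_2\big\rangle-G\langle\phi_yU_c\rangle .
\end{equation}

Taking $\vartheta'=0$, we see that every coefficient $\mathcal J_j$ tends to $0$ at $+\infty$. At $-\infty$ we take $\vartheta'=\vartheta$. Then the coefficients $w_0,w_1$ of $w$ are exponentially small and the others are subexponential. In particular $\mathcal J_2(-\infty)=0$. At $\ve=0$ we have $s=-k^2$ and
$$
\int\partial_ce(Q)\,dy=-\tfrac12(c+k^2)M'(c)\ne0 .
$$
Integrating the order $\ve^2$ of \eqref{cons} gives $G_2=0$.

The average of \eqref{prof} at order $\ve^2$ now shows that
$$
\langle U_2\rangle''-c\langle U_2\rangle+f'(Q)\langle U_2\rangle+\tfrac14f''(Q)|\psi|^2-R_2Q
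$$
is constant. By \eqref{left}, $\langle U_2\rangle$ has a limit at $-\infty$. Since $|\psi|\to1$ at both ends, this limit is $0$.

Consequently $w_2=\re(Be^{2i\theta+ik_2y})+o(1)$ at $-\infty$. With $d=k_2^2-k^2$ we have $H_2=-dw_2+o(1)$, and \eqref{Jquad} gives
$$
\mathcal J_4(-\infty)=-\Big(k_2^2d+\frac{d^2}2+\frac{(c+k^2)d}2\Big)\frac{|B|^2}2=-\frac d4(c+3k_2^2)|B|^2 .
$$
Integrating the order $\ve^4$ of \eqref{cons}, we get $-\frac12(c+k^2)M'G_4=\mathcal J_4(-\infty)$. This is \eqref{Gamma}.
\end{proof}

\subsection{Recomposition of the approximate solution}
Fix $N\ge6$ and $\Lambda\ge N/a$, and put $\ell=\Lambda|\log\ve|$. Let $\zeta$ be smooth, with $\zeta=0$ on $(-\infty,-3]$ and $\zeta=1$ on $[-2,\infty)$. From now on $R$ and $G$ denote the series truncated at order $N$, and
$$
\cU(\theta,y,c):=Q_c(y)+\Phi_\ve(\theta+ky)+\zeta(y/\ell)\sum_{j=1}^N\ve^jW_j .
$$
The function $W_1$ is bounded. For $y\ge-3\ell$, the $W_j$ and their derivatives are $O(\ve^{-\kappa}e^{-a_0y_+})$ for every $\kappa>0$. By Taylor's formula, $S[\cU]$ and its derivatives satisfy
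\begin{equation}\label{respoint}
S[\cU]=O(\ve^Ne^{-a_0y_+}e^{-y_-/(4\Lambda)})\quad\text{for }y\ge-2\ell ,
\end{equation}
because $e^{-y_-/(4\Lambda)}\ge\ve^{1/2}$ there. For $y\le-2\ell$, $S[\cU]$ is bounded. Thus
\begin{equation}\label{res}
\|S[\cU]\|_a\le C\ve^N,\qquad \|\cU-Q_c\|_{L^\infty}\le C\ve,\qquad G=\ve^4\Gamma+O(\ve^6).
\end{equation}

\section{Preliminary stability results}

\subsection{Stability in the weighted space}

\begin{prop}\label{stab}
Let $J_0$ be a compact subset of the interior of $J$. There exist $\delta,\ve_0,\gamma,C>0$ such that the following holds. Let $\ve<\ve_0$ and $c_0\in J_0$, let $u$ satisfy \eqref{data} and \eqref{tube}, and put $\eta=\|u(0)-\cU(0,\cdot,c_0)\|_a$. Then there are $C^1$ functions $c(t)\in J$ and $\rho(t)$, with $|c(0)-c_0|+|\rho(0)|\le C\eta$, such that
$$
w(t,y):=u(t,\rho+y)-\cU(k\rho+\Omega t,y,c)
$$
satisfies, on $[0,T]$,
\begin{equation}\label{decay}
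\|w\|_a+|\rho'-c-R(c)|+|c'-G(c)|\le C(\eta e^{-\gamma t}+\ve^N).
\end{equation}
\end{prop}

\begin{proof}
Note that $\eta\le C(\delta+\ve)$. We define $(c,\rho)$ by the condition $w\in E_c$. Since
\begin{equation}\label{matrix}
\int Q'Q=0,\qquad \int Q\,\partial_cQ=-\int Q'Y_c=\tfrac12M'(c)\ne0,
\end{equation}
the implicit function theorem applies at $t=0$. It continues to apply as long as $c$ is in the interior of $J$ and $\|w\|_a\le(\delta+\ve)^{1/2}$. The equation shows that $c,\rho$ are $C^1$. We work on this time interval, and write $o(1)$ for quantities tending to zero with $\delta+\ve$.

\emph{Uniform smallness.} Let $(\bar c,\bar\rho)$ realize \eqref{tube} up to a factor $2$. Then $Q_{\bar c}(\cdot+\rho-\bar\rho)-Q_c=o(1)$ in $L^2(-1,1)$. A translate of a soliton is determined by its restriction to $(-1,1)$, and this restriction tends to zero for large translations. By compactness, $|\bar c-c|+|\bar\rho-\rho|=o(1)$. So $c$ stays away from $\partial J$, and $\|w\|_{L^\infty}=o(1)$.

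\emph{Modulation equations.} Put $m_1=\rho'-c-R$ and $m_2=c'-G$. Then
$$
w_t=A_cw+\partial_y\big[(R+m_1)w-f(\cU+w)+f(\cU)+f'(Q)w\big]+m_1(\cU_y-k\cU_\theta)-m_2\,\cU_c-S[\cU].
$$
The periodic wave does not contribute to $\cU_y-k\cU_\theta$ or to $\cU_c$. In $L^2_a$ these functions equal $Q'+O(\ve)$ and $\partial_cQ+O(\ve)$. We differentiate the two orthogonality conditions and use \eqref{matrix}, \eqref{res} and the invariance of $E_c$. This gives
\begin{equation}\label{mod}
|m_1|+|m_2|\le o(1)\|w\|_a+C\ve^N .
\end{equation}

\emph{Decay.} Fix $t_1$ with $C_0e^{-\gamma_0t_1}\le\frac14$. On $[t_0,t_0+t_1]$ we have $c(t)-c(t_0)=o(1)$, so
$$
w_t=A_{c(t_0)}w+\partial_yg_1+g_2,\qquad \|g_1\|_a+\|g_2\|_a\le o(1)\|w\|_a+C\ve^N .
$$
Since $w(t_0)\in E_{c(t_0)}$, Duhamel's formula and Lemma \ref{lin}(ii) yield
$$
\sup_{[t_0,t_0+t_1]}\|w\|_a\le2C_0\|w(t_0)\|_a+C\ve^N,\qquad \|w(t_0+t_1)\|_a\le\tfrac12\|w(t_0)\|_a+C\ve^N .
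$$
Iterating and using \eqref{mod}, we obtain \eqref{decay}. This improves the assumed bound on $\|w\|_a$, so the decomposition persists up to time $T$.
\end{proof}

\subsection{A continuation criterion}
The following lemma is the classical energy method of \cite{Ka}, with a background.

\begin{lem}\label{cont}
Let $\tilde u$ be smooth on $[0,T]\times\R$ and bounded with all its derivatives. Suppose that $\cR:=\tilde u_t+(\tilde u_{xx}+f(\tilde u))_x$ belongs to $C([0,T];H^\infty\cap L^2_a)$. For $r_0\in H^\infty\cap L^2_a$, equation \eqref{gkdv} has a local solution $u=\tilde u+r$, with $r(0)=r_0$ and $r$ continuous in $H^\infty\cap L^2_a$. It extends, within $[0,T]$, as long as $\|r\|_{L^\infty}$ stays bounded.
\end{lem}

\begin{proof}
The energy method gives local existence in $H^\infty$, and continuation while $\|r\|_{H^2}$ is bounded. An $L^2$ estimate with truncated weights, followed by Duhamel's formula, gives the continuity in $L^2_a$. Suppose that $r$ is bounded. Then $\frac d{dt}\|r\|^2\le C(1+\|r\|^2)$. The functional
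$$
\mathcal H=\int\tfrac12r_x^2-\big(F(u)-F(\tilde u)-f(\tilde u)r\big)
$$
satisfies
\begin{equation}\label{Hid}
\mathcal H'=\int\big(r_{xx}+f(u)-f(\tilde u)\big)\cR-\int\tilde u_t\big(f(u)-f(\tilde u)-f'(\tilde u)r\big),
\end{equation}
so $\|r\|_{H^1}$ is bounded. In the derivative of $\int r_{xx}^2-\frac53f'(u)r_x^2$, the terms $\int(f'(u))_xr_{xx}^2$ cancel. The worst remaining terms are bounded by $C\int|r_x|^3|r_{xx}|+|r_x|^5\le C(1+\|r_{xx}\|^2)$. Gronwall's lemma concludes.
\end{proof}

\section{Proof of the main theorems}

\subsection{Proof of Theorems \ref{T2} and \ref{T1}}
Theorem \ref{T2} is Proposition \ref{stab} with $N=6$ and $\ve_0\le\delta$, combined with \eqref{res}.

For Theorem \ref{T1}, let $Z$ be the zero set of $B(c_0,\cdot)$, described by Theorem \ref{T3}. For $k\notin Z$, take $J_0=\{c_0\}$ and $J$ so small that $a<\min_J\sqrt c$ and $\Gamma\ge\Gamma_0>0$ on $J$. Integrating the law for $c'$ gives, for small $\ve$,
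$$
|J|\ge c(T)-c(0)\ge\tfrac12\Gamma_0\ve^4T-C .
$$
Hence $T\le C\ve^{-4}$. By Lemma \ref{cont} with $\tilde u=\phi_\ve$, the solution in (1) exists as long as \eqref{tube0} holds, which proves (1). In (2), the periodic function $\phi_\ve(T_0,\cdot+x_0)-\phi_\ve(0)$ belongs to $L^2_a$, so it vanishes. Then \eqref{data}--\eqref{tube0} would hold for every $T$, a contradiction. \qed

\subsection{Proof of Theorem \ref{T4}}
Let $f(u)=u^4$, $J=[\frac12,2K]$ and $J_0=[\frac34,\frac32K]$, and fix $a$. By scaling, $\Gamma(c,k)=c^{7/6}\Gamma(1,k/\sqrt c)$. By Theorem \ref{T3}, $\Gamma(1,k)$ is equivalent to a positive multiple of a power of $k$ as $k\to0$. So, for small $k$,
\begin{equation}\label{ratio}
0<\max_J\Gamma(\cdot,k)\le C(K)\min_J\Gamma(\cdot,k).
\end{equation}
In particular $\tau_K$ is finite. Let
$$
c_*'=G(c_*),\qquad \rho_*'=c_*+R(c_*),\qquad (c_*,\rho_*)(0)=(1,0).
$$
Then $c_*(t)=\mathbf c(\ve^4t)+O(\ve^2)$ on $[0,T_*]$, where $T_*=\tau_K\ve^{-4}$. Here and in Appendix A, $y=x-\rho_*(t)$. The next proposition, proved in Appendix A, extends $\cU$ behind the soliton.

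\begin{prop}\label{wake}
For each small $k$ there is $\Lambda_0$ such that the following holds for all $N\ge8$, all $\Lambda\ge\max(\Lambda_0,N/a)$ and small $\ve$. There is a function $\tilde u$ on $[0,T_*]\times\R$, as in Lemma \ref{cont} and with derivatives bounded uniformly in $\ve$, such that:
\begin{enumerate}
\item[(i)] $\tilde u=\cU(k\rho_*+\Omega t,y,c_*)$ for $y\ge-\ell$, $\tilde u=0$ for $x\le-C\ve^{-4}$, and $|\tilde u-Q_{c_*}(y)|\le C\ve$;
\item[(ii)] $\|\cR(t)\|_{H^2}\le C\ve^{7.9}$;
\item[(iii)] for $y\le-\ell_0:=-\Lambda_0|\log\ve|$, the function $\tilde u-v$ and its first derivatives are $O(\ve^2)$, where
$$
v=\ve\re\big(\alpha(\ve^4t,\ve^4x)e^{i(kx+k^3t)}\big).
$$
The function $\alpha$ and its derivatives are bounded, and its support is bounded, uniformly in $\ve$.
\end{enumerate}
\end{prop}

Take $N\ge a\Lambda_0+30$. Let $u=\tilde u+r$ be the solution with $r(0)=0$. We work on an interval $[0,T]\subset[0,T_*]$ on which
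\begin{equation}\label{boot}
\|r\|_{L^\infty}\le\ve^2 .
\end{equation}
By Lemma \ref{cont}, it suffices to improve this bound.

\medskip\noindent\textbf{1. Near and ahead of the soliton.}
Proposition \ref{stab} applies with $\eta\le Ce^{-a\ell}\le C\ve^N$. Since $\partial_cG=O(\ve^4)$, Gronwall's lemma gives $|c-c_*|\le C\ve^{N-4}$, and then $|\rho-\rho_*|\le C\ve^{N-8}$. Therefore
\begin{equation}\label{front}
\|r\|_{L^2(y\ge-\ell_0)}\le C\ve^{N-8-a\Lambda_0}\le\ve^{20}.
\end{equation}

\medskip\noindent\textbf{2. Behind the soliton.}
Put $q=4v^3$ and $g(t,x,r)=(\tilde u+r)^4-\tilde u^4-qr$. Then
\begin{equation}\label{req}
r_t+r_{xxx}=-(qr+g)_x-\cR .
\end{equation}
By (iii) and \eqref{boot}, $g$ and its partial derivative in $x$ at fixed $r$ are $O(\ve^4|r|)$ for $y\le-\ell_0$. They are $O(|r|)$ elsewhere. Using \eqref{front} and integrating by parts,
\begin{equation}\label{L2}
\|qr+g\|\le C\ve^3\|r\|+C\ve^{20},\qquad
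\frac d{dt}\|r\|^2=-\int q_xr^2+O\big(\ve^4\|r\|^2+\ve^{7.9}\|r\|\big).
\end{equation}
The coefficient $q_x$ has size $\ve^3$, which is too large for times of order $\ve^{-4}$. We remove it by a normal form correction \cite{Sh}.

Split $r=r^\flat+r^\sharp$, where $r^\flat$ has Fourier support in $|\xi|\le\ve^2$ and $r^\sharp$ in the complement. Taking the Fourier transform of the slow amplitudes, write
$$
q_x=\ve^3\sum_{n=\pm1,\pm3}\int a_n(\ve^4t,\nu)\,e^{i(mx+nk^3t)}\,d\nu,\qquad m=nk+\ve^4\nu .
$$
The $a_n$ and their derivatives decay rapidly in $\nu$, so the range $|\nu|>\ve^{-1}$ contributes $O(\ve^4)$ in $L^\infty$. For $|\nu|\le\ve^{-1}$, set $\xi'=-m-\xi$ and
$$
\Psi=nk^3+\xi^3+\xi'^3=nk^3-m^3+3m\xi\xi' .
$$
If $n=\pm1$, then $nk^3-m^3=O(\ve^3)$. If $n=\pm3$, then $\Psi=nk^3-m^3/4-3m(\xi+m/2)^2$ has no zero. In both cases
$$
|\Psi|\ge C^{-1}\ve^2(1+\xi^2)\quad\text{whenever }|\xi|,|\xi'|>\ve^2 .
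$$
With the unitary Fourier transform, define
$$
\mathcal N=\ve^3\re\sum_n\int_{|\nu|\le\ve^{-1}}a_n(\ve^4t,\nu)e^{ink^3t}\int\frac{\widehat{r^\sharp}(\xi)\,\widehat{r^\sharp}(\xi')}{i\Psi}\,d\xi\,d\nu .
$$
The underlying bilinear form has norm $O(\ve)$ on $H^{-1}\times L^2$. Hence $|\mathcal N|\le C\ve\|r\|^2$, and \eqref{req} and \eqref{L2} give
$$
\mathcal N'=\int q_x(r^\sharp)^2+O\big(\ve^4\|r\|^2+\ve^{7.9}\|r\|\big).
$$
Moreover $\big|\int q_x(r^2-(r^\sharp)^2)\big|\le C\ve^3\|r^\flat\|\,\|r\|$. For the low frequencies we use the derivative in \eqref{req}:
$$
\frac d{dt}\|r^\flat\|^2\le C\|r^\flat\|\big(\ve^5\|r\|+\ve^{7.9}\big).
$$
It follows that $\mathcal Z=\|r\|^2+\mathcal N+\ve^{-2}\|r^\flat\|^2$ satisfies
$$
\mathcal Z'\le C\ve^4\mathcal Z+C\ve^{6.9}\mathcal Z^{1/2},\qquad \mathcal Z(0)=0 .
$$
Thus $\|r\|\le C\ve^{2.9}$ on $[0,T]$.

\medskip\noindent\textbf{3. Conclusion.}
By \eqref{Hid}, (ii), (iii) and \eqref{front},
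$$
|\mathcal H'|\le C\big(\ve^{7.9}\|r\|+\ve^3\|r\|^2+\ve^{40}\big)\le C\ve^{8.8}.
$$
So $\|r_x\|\le C\ve^{2.4}$, and $\|r\|_{L^\infty}\le\|r\|^{1/2}\|r_x\|^{1/2}\le C\ve^{2.65}$. This improves \eqref{boot}, so we may take $T=T_*$. Theorem \ref{T4} follows from (i). \qed

\appendix

\section{Proof of Proposition \ref{wake}}

Put $h=\ve^4$, $\tau=ht$, $X=hx$ and $P(\tau)=h\rho_*$. As functions of $(\tau,\ve)$, $c_*$ and $P$ are smooth up to $\ve=0$. The same will be true of all phases and amplitudes below.

\medskip\noindent\textbf{1. Phases.}
Fix a small $\tau_0\in(0,\tau_K)$, and solve the equations for $c_*,\rho_*$ back to $\tau=-\tau_0$. Extend $P$ to all $\tau\le\tau_K$ so that
$$
P'\ge\tfrac14,\qquad |P''|\le2\max_J\Gamma,\qquad P''=0\ \text{ for }\tau\le-2\tau_0 .
$$
For $1\le j\le7$ we solve, in the region $X\le P(\tau)$,
$$
\partial_\tau S_j=(\partial_XS_j)^3,\qquad S_j(\tau,P(\tau))=j\,(kP(\tau)+\Omega\tau).
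$$
On the boundary, $\kappa_j=\partial_XS_j$ is the real root of $\kappa_j^3+P'\kappa_j=j(\Omega+kP')$. Hence
$$
\kappa_j=jk+O(k^3),\qquad \kappa_j'=O(k^3|P''|).
$$
The characteristic issued at time $\tau'$ is $X=P(\tau')-3\kappa_j(\tau')^2(\tau-\tau')$. Its derivative in $\tau'$ is at least $\frac14-Ck^4\tau_K\max_J\Gamma$. Since $\tau_K\le K/\min_J\Gamma$, this is positive for small $k$ by \eqref{ratio}. So the characteristics foliate the region, $S_j$ is smooth, and $\partial_XS_j=jk+O(k^3)$ everywhere.

For $f(u)=u^4$, the first harmonic of $\Phi_\ve^4$ is $O(\ve^7)$. Hence $\Omega=k^3+O(\ve^6)$, and on bounded sets, with derivatives,
\begin{equation}\label{S1}
S_1=kX+k^3\tau+O(\ve^6).
\end{equation}
We set $S_{-j}=-S_j$ and $S_0=0$.

\medskip\noindent\textbf{2. Absence of resonances.}
Call a finite family $(j_i)$ of integers \emph{trivial} if at most one element remains after deleting the zeros and the pairs of opposite elements. We claim that a nontrivial family with $\sum|j_i|\le9$ satisfies
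\begin{equation}\label{nonres}
\sum j_i^3\ne n^3,\qquad n:=\sum j_i .
\end{equation}
Suppose that equality holds, and adjoin $-n$ to the family. The positive and the negative elements then form two partitions of an integer $m$ with the same sum of cubes, and $2m-|n|\le9$. It suffices to show that these partitions coincide, for the family is then trivial.

This is clear if one of them has a single part. Otherwise $|n|\le m-1$, so $m\le8$. If $m=8$, then $|n|=7$ and one partition is $(7,1)$. It is the only partition of $8$ into at least two parts with the largest sum of cubes. For $m=7$, the sums of cubes of the fifteen partitions are
$$
343,\ 217,\ 133,\ 127,\ 91,\ 73,\ 67,\ 55,\ 43,\ 37,\ 31,\ 25,\ 19,\ 13,\ 7,
$$
which are distinct. Adding parts equal to $1$ reduces $m<7$ to this case. This proves \eqref{nonres}.

For such a family with $|j_i|\le7$, and small $k$, the phase $S=\sum S_{j_i}$ therefore satisfies
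\begin{equation}\label{ell}
|\partial_\tau S-(\partial_XS)^3|=k^3\Big|\sum j_i^3-n^3+O(k^2)\Big|\ge\tfrac12k^3 .
\end{equation}

\medskip\noindent\textbf{3. Amplitudes.}
Let $o_j=|j|$ for $j\ne0$ and $o_0=4$. We look for a real function $V=V_1+V_4+V_7$, where
$$
V_1=\sum_{|j|\le7}\ve^{o_j}\alpha_j(\tau,X)e^{iS_j/h},\qquad\alpha_{-j}=\bar\alpha_j,
$$
and $V_4,V_7$ are sums of monomials of degrees $4$ and $7$. A \emph{monomial} is a product of factors $\ve^{o_{j_i}}(\partial^{l_i}\alpha_{j_i})e^{iS_{j_i}/h}$ and of a smooth coefficient. Its \emph{weight} is $\sum o_{j_i}$. It is called trivial if $(j_i)$ is trivial.

By \eqref{ell} and a finite Neumann series, $\partial_t+\partial_x^3$ can be inverted modulo $O(\ve^{10})$ on nontrivial monomials of weight at most $9$. We choose $V_4$ to cancel those in $\partial_x(V_1^4)$, and then $V_7$ to cancel those in $\partial_x(4V_1^3V_4)$. Since $V^4=V_1^4+4V_1^3V_4+O(\ve^{10})$, only trivial monomials remain.

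A trivial monomial of degree $4$ with phase $S_j$, $j\ne0$, contains a factor $\alpha_0$. Its weight is therefore at least $|j|+6$. The same bound holds in degree $7$. Trivial monomials with phase $0$ have weight at least $6$, except for $6\ve^4|\alpha_1|^4$, and on all of them $\partial_x$ gains a factor $h$. After division by $h\ve^{o_j}$, the remaining equations are
$$
\big(\partial_\tau-3(\partial_XS_j)^2\partial_X-3\,\partial_XS_j\,\partial_X^2S_j\big)\alpha_j=\ve^2N_j(\alpha)\quad(1\le j\le7),\qquad
\partial_\tau\alpha_0+6\partial_X|\alpha_1|^4=\ve^2N_0(\alpha).
$$
The $N_j$ are polynomials without constant term in the amplitudes and their derivatives.

We prescribe $\alpha_j=\beta_j(\tau,\ve)$ on $X=P(\tau)$, with $\beta_j=0$ for $\tau\le-\tau_0$. We solve along characteristics with zero right-hand sides, and then iterate twice, inserting the previous iterate on the right. The equations then hold up to $O(\ve^6)$. All amplitudes vanish for $\tau\le-\tau_0$ and have bounded support. Thus, with all $x$-derivatives,
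\begin{equation}\label{Vres}
V_t+(V_{xx}+V^4)_x=O(\ve^{10})\quad\text{for }y\le0,
\end{equation}
and $V$ is supported in an interval of length $O(\ve^{-4})$.

\medskip\noindent\textbf{4. Matching.}
Substitute $X=P(\tau)+hy$. Then $S_j/h=j\theta+\kappa_j(\tau)y+O(hy^2)$, with $\theta=k\rho_*+\Omega t$. The cancellations in Step 3 hold monomial by monomial, so we may treat $\theta$ as an independent variable. Since $\Gamma>0$, we may use $c=c_*$ in place of $\tau$.

In this way $V$ has a Taylor expansion $\sum_{l\ge1}\ve^l\cV_l(\theta,y,c)$, which solves \eqref{prof} through order $7$. Each $\cV_l$ contains only harmonics $|j|\le l$. Its coefficients are sums of polynomials in $y$ times purely oscillating exponentials. We choose the $\beta_j$ so that $U_l-\cV_l$ is exponentially small at $-\infty$ for $l\le7$ and $\tau\ge-\tau_0/2$.

Suppose that this holds below order $l$. Subtracting the two equations at order $l$, we see that $(\omega\partial_\theta+\partial_y^3-c\partial_y)(U_l-\cV_l)$ is exponentially small. By \eqref{left}, up to an exponentially small term,
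\begin{equation}\label{free}
U_l-\cV_l=\sum_{|j|\le l}b_j(c)\,e^{ij\theta+ik_jy}.
\end{equation}
For $l\le3$ we have $b_0=0$, by parity and Proposition \ref{drift}. We may therefore add $\ve^{l-o_j}b_j(c_*)$ to $\beta_j$, after multiplying it by a cutoff that vanishes for $\tau\le-\tau_0$.

We check that this has the desired effect. Derivatives of the amplitudes enter $V_4+V_7$ only at order $\ve^8$. So, through order $l$, the only change in the values at $y=0$ is the addition of $\ve^l\sum b_je^{ij\theta}$. At the first order at which the expansion changes, the change solves the homogeneous equation. It is thus a sum of waves $e^{ij\theta+ik_jy}$, and is determined by its value at $y=0$. Hence the lower orders are unchanged, and the sum \eqref{free} is added to $\cV_l$. This completes the induction.

\medskip\noindent\textbf{5. Gluing.}
Let $\kappa_0>0$ be a common decay rate of $U_l-\cV_l$ for $0\le l\le7$, with $\cV_0=0$. It depends only on $U_0,\dots,U_7$, hence not on $N$ or $\Lambda$. Put $\Lambda_0=8/\kappa_0$. For $-2\ell\le y\le-\ell_0$, the difference $\cU-V$ and its derivatives are $O(\ve^{8-\kappa})$ for every $\kappa>0$. Define
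$$
\tilde u=\zeta_1\,\cU(k\rho_*+\Omega t,y,c_*)+(1-\zeta_1)V,\qquad \zeta_1=\zeta(y/\ell-1).
$$
Property (i) is clear. In $H^2$, the error is $O(\ve^8)$ on $y\le-2\ell$ by \eqref{Vres}, $O(\ve^{7.9})$ on the overlap, and $O(\ve^N)$ on $y\ge-\ell$ by \eqref{respoint}. This is (ii). Finally, (iii) follows from \eqref{S1} with $\alpha=2\alpha_1e^{i(S_1-kX-k^3\tau)/h}$, extended smoothly across $X=P(\tau)$. \qed

\section{Proof of Theorem \ref{T3}}

Rescaling $t$ and $x$ and replacing $f$ by $f/c$, we assume that $c=1$, and write $A=A_1$. For $y>0$ we have $Q'=-Q(1-2F(Q)/Q^2)^{1/2}$. Hence, for large $|y|$, $Q$ is a convergent power series in $e^{-|y|}$, with first coefficient $q_1>0$.

\subsection{Analytic continuation}
Let $\Sigma$ be the set of $(\lambda;\mu_1,\mu_2,\mu_3;\nu_1,\nu_2,\nu_3)$ such that the $\mu_i$ are the roots of $p_\lambda$, the $\nu_i$ are the roots of $p_{2\lambda}$, and all these roots are simple. It is a covering of the $\lambda$-plane minus four points.

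Each cubic has monodromy group $\mathfrak S_3$. The branch points are $\pm2/\sqrt{27}$ for the first and $\pm1/\sqrt{27}$ for the second. Since these are distinct, the joint monodromy group is $\mathfrak S_3\times\mathfrak S_3$. So $\Sigma$ is a \emph{connected} Riemann surface.

For a root $\mu$ of $p_\lambda$, the equation $(\lambda-A)w=0$ has the Frobenius solutions
$$
e^\pm_\mu=e^{\mu y}\Big(1+\sum_{j\ge1}a_j^\pm e^{\mp jy}\Big)\quad\text{near }\pm\infty,
$$
which we extend to $\R$ by the equation. The recursion for $a_j^\pm$ divides by $p_\lambda(\mu\mp j)$. We define $e_\nu^\pm$ in the same way, with $2\lambda$ in place of $\lambda$. The denominators do not vanish identically on $\Sigma$ and grow like $j^3$. So the series converge away from the zeros of the denominators, and the solutions are meromorphic on $\Sigma$. The equation has no second order term, so Wronskians do not depend on $y$.

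The \emph{physical points} of $\Sigma$ are given by
$$
\lambda=i(k^3+k),\qquad\mu_2=ik,\qquad\nu_2=ik_2,\qquad\re\mu_1<0,\qquad\re\nu_1<0 .
$$
They form an analytic curve parametrized by $k\in\R$, including $k=0$. By Lemma \ref{lin}(ii), the Wronskians
$$
\Delta_1=\Wr(e^+_{\mu_1},e^-_{\mu_2},e^-_{\mu_3}),\qquad \Delta_2=\Wr(e^+_{\nu_1},e^-_{\nu_2},e^-_{\nu_3})
$$
are nonzero at physical points with $k>0$. The function $\psi$ of \eqref{psichi} continues meromorphically to $\Sigma$ through the condition
\begin{equation}\label{psic}
\psi=e^+_{\mu_2}+b\,e^+_{\mu_1}\in\Span(e^-_{\mu_2},e^-_{\mu_3}).
\end{equation}
The coefficients in \eqref{psic} are holomorphic wherever the Frobenius solutions are holomorphic and $\Delta_1\ne0$.

We now expand $\psi$ at $+\infty$ and at $-\infty$ by \eqref{psic}, and solve
$$
(2\lambda-A)\chi^\pm=-\tfrac14(f''(Q)\psi^2)'
$$
term by term at each end. The denominators are
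\begin{equation}\label{den}
p_{2\lambda}(\mu_i+\mu_l-j),\ \ i,l\in\{1,2\},\ \text{for }\chi^+;\qquad
p_{2\lambda}(\mu_i+\mu_l+j),\ \ i,l\in\{2,3\},\ \text{for }\chi^-,
\end{equation}
with $j\ge0$. As $\lambda\to\infty$ they are equivalent to $-6\lambda$ or $3\lambda$, so they do not vanish identically. Hence $\chi^\pm$ are meromorphic on $\Sigma$. The difference $D=\chi^+-\chi^-$ solves the homogeneous equation and does not depend on the order of the $\nu_i$.

At physical points, outside a discrete subset of $\Sigma$, we have
$$
\chi\in\chi^++\mathbb Ce^+_{\nu_1},\qquad \chi\in\chi^-+Be^-_{\nu_2}+\mathbb Ce^-_{\nu_3}.
$$
So $B$ coincides there with the meromorphic function
$$
\mathcal B=\Wr(e^+_{\nu_1},D,e^-_{\nu_3})/\Delta_2 .
$$
If $\mathcal B\not\equiv0$, the second assertion of Theorem \ref{T3} follows, including the behavior at $k=0$.

\begin{lem}\label{D0}
If $\mathcal B\equiv0$, then $\chi^+\equiv\chi^-$ on $\Sigma$.
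\end{lem}

\begin{proof}
Permuting the $\nu_i$, we get $D\in\Span(e^+_{\nu_i},e^-_{\nu_j})$ for all $i\ne j$, at a generic point. Since $\Delta_2\not\equiv0$, the choices $(i,j)=(1,2)$ and $(1,3)$ give $D\in\mathbb Ce^+_{\nu_1}$. In the same way $D\in\mathbb Ce^+_{\nu_2}$. So $D=0$.
\end{proof}

When $f$ is not a polynomial of degree at most $3$, it therefore suffices to find a point of $\Sigma$ at which $\chi^-$ is holomorphic and $\chi^+$ is not.

\subsection{The integrable nonlinearities}
Put $z=e^{-(x-t)}$ and $\zeta=e^{\mu x-\mu^3t}$. For generic $\mu$, equation \eqref{gkdv} has a unique formal solution $u=\sum u_{j,l}z^j\zeta^l$ with $u_{0,0}=0$, $u_{1,0}=q_1$ and $u_{0,1}=1$. It is given by
\begin{equation}\label{rec}
d_{j,l}\,u_{j,l}=-(l\mu-j)\,[f(u)]_{j,l},\qquad d_{j,l}=(l\mu-j)^3+j-l\mu^3 ,
\end{equation}
where $[\,\cdot\,]_{j,l}$ is the coefficient of $z^j\zeta^l$. The $u_{j,l}$ are rational in $\mu$. Let $\lambda=\mu-\mu^3$. The terms with $l=0$ and $l=1$ give $Q$ and $e_\mu^+$. The part of $\chi^+$ produced by $(e^+_\mu)^2$ is
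\begin{equation}\label{mumu}
\tfrac12\sum_{j\ge0}u_{j,2}\,e^{(2\mu-j)y}.
\end{equation}

\begin{lem}\label{gardner}
If $f(u)=\alpha u^2+\beta u^3$, then, for any $q_1$, the $u_{j,l}$ have no poles other than $\mu=0,1$. If $c=1$ is admissible, then $B\equiv0$.
\end{lem}

\begin{proof}
We use the classical two-soliton solution \cite{Wa}, in Hirota's form \cite{Hi}. Suppose that $\beta\ne0$, and put $\gamma^2=-2/\beta$ and $\kappa=\alpha\gamma/3$. Then $u=\gamma\,\partial_x\log(\tau_+/\tau_-)$ solves \eqref{gkdv} provided
$$
(D_t+D_x^3)\,\tau_+\cdot\tau_-=0,\qquad(D_x^2-\kappa D_x)\,\tau_+\cdot\tau_-=0 .
$$
By direct substitution, these equations hold for
$$
\tau_\pm=1+a_\pm z+b_\pm\zeta+\Big(\frac{\mu+1}{\mu-1}\Big)^2a_\pm b_\pm z\zeta,\qquad
a_\pm=\frac{q_1(\kappa\mp1)}{2\gamma},\qquad b_\pm=\frac{\kappa\pm\mu}{2\gamma\mu^2}.
$$
This proves the first claim for $\beta\ne0$. It extends to $\beta=0$ because $u_{j,l}$ is polynomial in $(\alpha,\beta)$.

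For $\mu=ik$, the coefficients of $\zeta$ and $\zeta^2$ in $u$ are rational functions of $z$, regular at $0$ and at $\infty$. The same holds for $\beta=0$, by the KdV formula $u=(6/\alpha)\partial_x^2\log\tau$, with $\tau$ of the same form. They have no pole on $z>0$, since they solve linear differential equations with regular coefficients there. By uniqueness they give $\psi$ and $2\chi$. So $e^{-2iky}\chi$ has a limit at $-\infty$. Since $k_2\ne2k$, we get $B=0$.
\end{proof}

\subsection{The non-integrable nonlinearities}
Write
$$
f(u)=\alpha u^2+\beta u^3+f_pu^p+O(u^{p+1}),\qquad p\ge4,\quad f_p\ne0,
$$
and put $n=p-2\ge2$. Then
$$
d_{n,2}(\mu)=6\mu(\mu-n)^2-(n^3-n)
$$
has a real root $\mu_*>n$. Let $u^0_{j,l}$ be the coefficients for the nonlinearity $\alpha u^2+\beta u^3$, with the same $q_1$. By \eqref{rec}, $u_{j,l}=u^0_{j,l}$ for $j+l<p$, and
$$
u_{n,2}=u^0_{n,2}-\binom p2f_p\,q_1^n\,\frac{2\mu-n}{d_{n,2}(\mu)} .
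$$
By Lemma \ref{gardner}, $u_{n,2}$ has a pole at $\mu_*$. Hence so does the function \eqref{mumu}. It remains to show that nothing cancels this pole.

For real $\mu\ge2$ and $\lambda=\mu-\mu^3<0$, the other two roots of $p_\lambda$ are
$$
\varrho=-\frac\mu2+i\,I(\mu)\quad\text{and}\quad\bar\varrho,\qquad I(\mu):=\Big(\frac34\mu^2-1\Big)^{1/2}.
$$
The three roots have distinct imaginary parts, so their Frobenius solutions are holomorphic there. Consider a point of $\Sigma$ with $(\mu_1,\mu_2,\mu_3)=(\varrho,\mu_*,\bar\varrho)$.

\begin{lem}\label{evans}
At this point $\Delta_1\ne0$.
\end{lem}

\begin{proof}
For any $\mu\ge2$, write $e_i^+=\sum_jT_{ij}e_j^-$, with $i,j\in\{\varrho,\mu,\bar\varrho\}$. We must show that $T_{\varrho\varrho}\ne0$. The two bases have the same Wronskian, so $\det T=1$. Since the equation is real,
$$
\mathcal D(\mu):=\lim_{y\to+\infty}e^{-\mu y}e^-_\mu(y)=(T^{-1})_{\mu\mu}=|T_{\varrho\varrho}|^2-|T_{\varrho\bar\varrho}|^2 .
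$$
The function $\mathcal D$ is real and continuous on $[2,\infty)$. If it vanished, $e_\mu^-$ would decay at both ends, contradicting Lemma \ref{lin}(i).

The function $m=e^{-\mu y}e^-_\mu$ solves
$$
m(y)=1-\int_{-\infty}^y\mathcal K(y-y')f'(Q(y'))\,m(y')\,dy',
$$
where $\mathcal K(y)$ is the sum of the residues in $\xi$ of
$$
\frac{(\xi+\mu)\,e^{\xi y}}{\xi\,(\xi+\mu-\varrho)(\xi+\mu-\bar\varrho)} .
$$
For $y\ge0$ we have $|\mathcal K(y)|\le C/\mu$. Hence $\mathcal D(\mu)\to1$ as $\mu\to\infty$. So $\mathcal D>0$ on $[2,\infty)$, and $T_{\varrho\varrho}\ne0$.
\end{proof}

Thus the coefficients in \eqref{psic} are holomorphic at our point. We finally examine the denominators \eqref{den}. The roots of $p_{2\lambda}$ are
$$
\nu_*=2\mu_*-n\quad\text{and}\quad-\frac{\nu_*}2\pm i\,I(\nu_*).
$$
We have $\nu_*>\mu_*$ and $4I(\mu_*)^2-I(\nu_*)^2=\frac34(4n\mu_*-n^2-4)>0$. Therefore
$$
0<I(\mu_*)<I(\nu_*)<2I(\mu_*).
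$$
An exponent in \eqref{den} which involves $\varrho$ or $\bar\varrho$ has imaginary part $\pm I(\mu_*)$ or $\pm2I(\mu_*)$, so it is not a root of $p_{2\lambda}$. The exponents $2\mu_*+j$ are real and larger than $\nu_*$, so they are not roots either.

Consequently $\chi^-$ is holomorphic at this point, and so is every part of $\chi^+$ other than \eqref{mumu}, which has a pole. By Lemma \ref{D0}, $\mathcal B\not\equiv0$. Together with Lemma \ref{gardner}, this proves Theorem \ref{T3}. \qed

\begin{thebibliography}{99}

\bibitem{CMH} S. Chandramouli, Y. Mao and M. A. Hoefer, \emph{Bright traveling breathers in media with long-range, nonconvex dispersion}, arXiv:2309.09001.

\bibitem{EN} K.-J. Engel and R. Nagel, \emph{One-parameter semigroups for linear evolution equations}, Springer, 2000.

\bibitem{FLR} P. Forg\'acs, \'A. Luk\'acs and T. Roma\'nczukiewicz, \emph{Negative radiation pressure exerted on kinks}, Phys. Rev. D 77 (2008), 125012.

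\bibitem{Hi} R. Hirota, \emph{The direct method in soliton theory}, Cambridge University Press, 2004.

\bibitem{HMP} M. A. Hoefer, A. Mucalica and D. E. Pelinovsky, \emph{KdV breathers on a cnoidal wave background}, arXiv:2301.08154.

\bibitem{Ka} T. Kato, \emph{On the Cauchy problem for the (generalized) Korteweg--de Vries equation}, Adv. Math. Suppl. Stud. 8 (1983), 93--128.

\bibitem{KY} S. F. Krylov and V. V. Yan'kov, \emph{On the role of solitons in strong turbulence}, Sov. Phys. JETP 52 (1980).

\bibitem{KM} E. A. Kuznetsov and A. V. Mikhailov, \emph{Stability of stationary waves in nonlinear weakly dispersive media}, Sov. Phys. JETP 40 (1975), 855--859.

\bibitem{MCXH} Y. Mao, S. Chandramouli, W. Xu and M. A. Hoefer, \emph{Observation of traveling breathers and their scattering in a two-fluid system}, arXiv:2302.11161.

\bibitem{Ma} Y. Martel, \emph{Linear problems related to asymptotic stability of solitons of the generalized KdV equations}, SIAM J. Math. Anal. 38 (2006), 759--781.

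\bibitem{MM08} Y. Martel and F. Merle, \emph{Asymptotic stability of solitons of the gKdV equations with general nonlinearity}, Math. Ann. 341 (2008), 391--427.

\bibitem{MM11} Y. Martel and F. Merle, \emph{Description of two soliton collision for the quartic gKdV equation}, Ann. of Math. 174 (2011), 757--857.

\bibitem{MM15} Y. Martel and F. Merle, \emph{On the nonexistence of pure multi-solitons for the quartic gKdV equation}, Int. Math. Res. Not. (2015), 688--739.

\bibitem{Mu} C. Mu\~noz, \emph{On the inelastic 2-soliton collision for gKdV equations with general nonlinearity}, Int. Math. Res. Not. (2010), 1624--1719.

\bibitem{PW} R. L. Pego and M. I. Weinstein, \emph{Asymptotic stability of solitary waves}, Comm. Math. Phys. 164 (1994), 305--349.

\bibitem{Sh} J. Shatah, \emph{Normal forms and quadratic nonlinear Klein--Gordon equations}, Comm. Pure Appl. Math. 38 (1985), 685--696.

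\bibitem{SW} A. Soffer and M. I. Weinstein, \emph{Resonances, radiation damping and instability in Hamiltonian nonlinear wave equations}, Invent. Math. 136 (1999), 9--74.

\bibitem{Wa} M. Wadati, \emph{Wave propagation in nonlinear lattice I, II}, J. Phys. Soc. Japan 38 (1975), 673--686.

\bibitem{We} M. I. Weinstein, \emph{Lyapunov stability of ground states of nonlinear dispersive evolution equations}, Comm. Pure Appl. Math. 39 (1986), 51--68.

\bibitem{ZPSY} V. E. Zakharov, A. N. Pushkarev, V. F. Shvets and V. V. Yan'kov, \emph{Soliton turbulence}, JETP Lett. 48 (1988), 83--87.

\bibitem{Q26} \emph{Nonexistence of pure 2-solitons for the quartic generalized Korteweg--de Vries equation}, preprint, arXiv:2612.50125.

\end{thebibliography}
\end{document}
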